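\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sob}{\mathcal{S}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\dl}{\dim_{\ell^1}}

\title{On average Fourier decay and equidistribution beyond the spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

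\begin{abstract}
Datta and Jana proved that a probability measure on $\R$ of Fourier $\ell^1$-dimension greater than $39/64$ equidistributes at a polynomial rate along the expanding closed horocycles of $\SL_2(\Z)\backslash\SL_2(\R)$. We lower this threshold to $4/7$.

We then reach the optimal threshold $1/2$, without the Ramanujan--Petersson Conjecture, in mean square over the scales. If the dimension exceeds $1/2$, the total squared error over the heights $y\in[Y^2,Y]$ is bounded independently of $Y$, and almost every point is generic for the geodesic flow. The proof avoids Maass forms by combining the positivity of the measure with Deligne's bound. It also yields Khintchine's theorem for every measure of Fourier $\ell^1$-dimension greater than $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equidistribution of expanding horocycles}

Let $\X:=\SL_2(\Z)\backslash\SL_2(\R)$, with Haar probability measure $m_\X$, and put $n(x):=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $a(y):=\operatorname{diag}(y^{1/2},y^{-1/2})$. A Borel probability measure $\mu$ on $\R$ determines a measure on the closed horocycle of height $y$, namely
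$$\mu_y(\phi):=\int\phi(n(x)a(y))\d\mu(x).$$
We write $\Sob_\ell(\phi)$ for the sum of the sup norms of the Lie derivatives of $\phi$ of orders $0,\dots,\ell$, and $C_{\mathrm b}^\ell(\X)$ for the space of $C^\ell$ functions on which it is finite.

\begin{problem}\label{prob}
How much average decay of the coefficients $\widehat\mu(m):=\int e^{2\pi imx}\d\mu(x)$ forces $\mu_y\to m_\X$ as $y\to0$, and at what rate?
\end{problem}

\subsection{Average Fourier decay}

The decay is measured by the \emph{Fourier $\ell^p$-dimension}
$$\dim_{\ell^p}\mu:=\sup\Big\{s\le1\;\Big|\;\sum_{|m|\le X}|\widehat\mu(m)|^p\ll X^{1-s}\text{ for }X\ge1\Big\},$$
which is non-decreasing in $p$. Datta--Jana \cite[Theorem 1]{DJ} obtain a polynomial rate when $\dl\mu>\frac12+\frac7{64}=0.609375$. Here $\frac7{64}$ is the Kim--Sarnak exponent for Maass forms, and the Ramanujan--Petersson Conjecture would give the threshold $\frac12$. As far as we know, theirs is the best unconditional result for general measures. Our first theorem improves it.

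\begin{theorem}\label{thm1}
Let $\mu$ be a Borel probability measure on $\R$ with
$$\dl\mu>\tfrac47=0.571428\ldots,$$
or merely with $\dim_{\ell^{8/7}}\mu>\frac47$. For each $0<\eta<\frac78(\dim_{\ell^{8/7}}\mu-\frac47)$ there is an $\ell\in\N$ such that
$$\mu_y(\phi)=m_\X(\phi)+O_{\mu,\eta}\left(y^\eta\Sob_\ell(\phi)\right),\qquad \phi\in C_{\mathrm b}^\ell(\X),\quad 0<y\le1.$$
The estimate is uniform over all translates of $\mu$.
\end{theorem}

Our second theorem, which takes up most of the paper, covers the whole conjectural range unconditionally.

\begin{theorem}\label{thm2}
Let $\mu$ be a Borel probability measure on $\R$ with
$$\dl\mu>\tfrac12,$$
and let $\phi\in C^5_{\mathrm b}(\X)$. Then, uniformly in $0<Y<1$,
\begin{equation}\label{eq:meansquare}
\int_{Y^2}^{Y}|\mu_y(\phi)-m_\X(\phi)|^2\frac{\d y}{y}\ll_\mu\Sob_5(\phi)^2.
\end{equation}
Moreover, for $\mu$-almost every $x$ and every $\epsilon>0$, as $T\to\infty$,
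\begin{equation}\label{eq:generic}
\frac1T\int_0^T\phi(n(x)a(e^{-t}))\d t=m_\X(\phi)+O_{x,\phi,\epsilon}\left(T^{-1/2+\epsilon}\right).
\end{equation}
\end{theorem}

\begin{remark}
The interval $[Y^2,Y]$ has logarithmic length $\log(1/Y)$. By \eqref{eq:meansquare}, the part of it on which the error exceeds $\epsilon$ has logarithmic length $O_{\mu,\phi}(\epsilon^{-2})$, however small $Y$ is. We do not rule out these exceptional scales. For $\frac12<\dl\mu\le\frac47$, convergence along \emph{all} $y\to0$ remains open in general, and so does a polynomial rate.
\end{remark}

\begin{corollary}\label{cor}
For $i=1,2$, let $\mu_i$ be a compactly supported probability measure with $\mu_i(I)\ll|I|^{s_i}$ for all intervals $I$. The conclusion of Theorem \ref{thm1} holds for $\mu_1\ast\mu_2$ if $s_1+s_2>\frac87$. That of Theorem \ref{thm2} holds if $s_1+s_2>1$.
\end{corollary}

The corresponding condition in \cite[Corollary 2]{DJ} is $s_1+s_2>\frac{39}{32}$.

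\subsection{Sharpness of Theorems \ref{thm1} and \ref{thm2}}\label{sec:sharp}

Neither $\frac12$ in Theorem \ref{thm2} nor $\frac47$ in the $\ell^{8/7}$ form of Theorem \ref{thm1} can be lowered. As in \cite{DJ}, the examples are due to Kaufman \cite{Kau}. For $0<\epsilon<1$ he constructs a measure $\mu$ with $\widehat\mu(m)\ll|m|^{-1/(2+\epsilon)+o(1)}$, carried by those $x$ for which $\|qx\|\le q^{-1-\epsilon}$ infinitely often. Here $\|\cdot\|$ is the distance to $\Z$. Thus $\dim_{\ell^p}\mu\ge p/(2+\epsilon)$ for $1\le p\le2$.

Let $\Ht$ be the imaginary part in the standard fundamental domain. If $\|qx\|\le q^{-1-\epsilon}$ for some $q\in[Q,Q^{1+\epsilon/8}]$, then $\Ht(n(x)a(y))\ge\frac12Q^{\epsilon/2}$ for $Q^{-2-3\epsilon/2}\le y\le Q^{-2-\epsilon}$. This contradicts \eqref{eq:generic} for a suitable $\phi$. That part of the cusp also has a smooth majorant with $\Sob_\ell\ll1$ and integral $O(Q^{-\epsilon/2})$. So \eqref{eq:meansquare}, with any $\Sob_\ell$ on the right, would bound the measure of these $x$ by $O((\log Q)^{-1/2})$. This is summable along $\log Q=(1+\epsilon/8)^k$, in contradiction with the Borel--Cantelli lemma. A polynomial rate is then impossible too.

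\subsection{Ideas and comparison with other work}

Theorem \ref{thm1} is a short addition to the spectral method of \cite{DJ}. We replace the pointwise bound on Hecke eigenvalues by their eighth moment, which comes from Kim's symmetric fourth power lift \cite{Kim}. The use of such moments in place of the Ramanujan--Petersson Conjecture is a familiar device.

Theorem \ref{thm2} needs a different argument. A fraction $p/q$ close to $x$ cuts the orbit $n(x)a(e^{-t})$ at the time $2\log q$. The past of the orbit is governed by a point $w\in\R/\Z$, and its future by a point $v\in\R/\Z$. We show that the joint distribution of $(v,w)$ under $\mu$ has essentially no Fourier coefficients in the positive quadrant. The sums of Kloosterman sums that occur in this quadrant involve only holomorphic forms, so Deligne's bound applies. Nothing comparable is available on the axes. But $\mu$ is positive, and one quadrant is enough to show that \emph{the past and the future are rarely both atypical} (Proposition \ref{prop:key}). Cutting repeatedly then controls the whole orbit.

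Several ingredients are classical. Combining Neumann series with the Petersson formula is part of the proof of Kuznetsov's formula; see \cite[Chapter 16]{IK}. Our use of peak functions follows the proof of the theorem of F.~and M.~Riesz, and measures with a vanishing quadrant of Fourier coefficients are familiar from polydisc theory \cite{Rud}. Controlling a sum through the smaller of two adjacent increments is an idea of Chentsov; see \cite[\S10]{Bil}. Lemma \ref{lem:first} is a version, for reduced fractions, of Yu's counting estimate \cite{Yu}.

\subsection{Background}

For Lebesgue measure the equidistribution of $\mu_y$ is classical \cite{Sar}. For self-similar measures, Simmons--Weiss \cite{SW} obtained almost sure genericity. Khalil--L\"uthi \cite{KL} proved a polynomial rate for certain rational self-similar measures, and B\'enard--He--Zhang \cite{BHZ} proved it for all self-similar measures. Shao \cite{Shao} has recently extended this to their non-degenerate $C^{1+\alpha}$ images. These works need no Fourier decay, but they rest on the random walk attached to the measure. No such structure is available in Problem \ref{prob}.

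\section{Application in Diophantine Approximation}

For a non-increasing $\psi:\N\to\R_{>0}$ put
$$\W(\psi):=\{x\in\R\mid\|qx\|<\psi(q)\text{ for infinitely many }q\in\N\}.$$
Yu \cite{Yu} showed that $\dl\mu>\frac12$ implies the convergence half of Khintchine's theorem. The divergence results of \cite{Yu,KL,DJ,BHZ,Shao} all use self-similarity. Chow--Yu \cite{CY} prove both halves for arbitrary measures on $[0,1]^k$ with $\dl\mu>k-\frac{k-1}{k+1}$, but no measure satisfies this when $k=1$. We settle the case $k=1$.

\begin{theorem}\label{thm3}
Let $\mu$ be a Borel probability measure on $\R$ with $\dl\mu>\frac12$. For every non-increasing $\psi$,
$$\mu(\W(\psi))=\begin{cases}0&\text{if }\sum\psi(q)<\infty,\\1&\text{if }\sum\psi(q)=\infty.\end{cases}$$
\end{theorem}

The threshold is optimal by \S\ref{sec:sharp}. The theorem applies to the convolutions of Corollary \ref{cor} when $s_1+s_2>1$. It also shows that the badly approximable numbers are null for every measure with $\dl\mu>\frac12$.

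\section{Fourier Theoretic Preliminaries}

\subsection{Convention}

We write $e(z):=e^{2\pi iz}$ and $\T:=\R/\Z$, and $\tau$ is the divisor function. Fourier coefficients and transforms of \emph{functions} are taken with the kernel $e(-mx)$. Thus $\nu(F)=\sum_m\widehat F(m)\widehat\nu(m)$ for a finite measure $\nu$ and a continuous $F$ on $\T$ with summable Fourier coefficients.

Fix $0<\beta<\frac12$; implied constants may depend on it. For a finite positive measure $\nu$ on $\R$ put
$$|\nu|:=\nu(\R),\qquad[\nu]:=\sup_{X\ge1}X^{\beta-1/2}\sum_{|m|\le X}|\widehat\nu(m)|\ \ge|\nu|.$$
Below, $\nu$ always satisfies $[\nu]<\infty$. In Theorems \ref{thm2} and \ref{thm3} we choose $\beta<\dl\mu-\frac12$, so that $[\mu]<\infty$. By Wiener's lemma $\nu$ has no atoms, and we may ignore rational $x$.

The divisor bound and a dyadic decomposition give
\begin{equation}\label{eq:l1}
\sum_{m\ne0}\frac{\tau(|m|)|\widehat\nu(m)|}{(1+|m|/X)^2}\ll[\nu]X^{(1-\beta)/2},\qquad X\ge1.
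\end{equation}
For $0\le\chi\in C^2(\T)$, expanding $\chi$ in its Fourier series gives
\begin{equation}\label{eq:mult}
[\chi\nu]\le[\nu]\sum_l|\widehat\chi(l)|(1+|l|)^{1/2}\ll\|\chi\|_{C^2}[\nu].
\end{equation}

\subsection{Counting fractions}

Fractions $p/q$ are always reduced, with $q\ge1$. To an irrational $x$ and a fraction $p/q$ we attach
\begin{equation}\label{eq:uvw}
u:=q(qx-p)\in\R,\qquad w:=-\frac{\bar p}{q}\in\T,\qquad v:=w-\frac1u\in\T,
\end{equation}
where $p\bar p\equiv1\bmod q$. For $Q\ge1$ and $0<\delta\le1$ let
$$\F_x(Q,\delta):=\{p/q\mid Q\le q<2Q,\ \delta/2\le|u|\le6\delta\}.$$
We write $c_q(m)$ for the Ramanujan sum, so that $c_q(0)$ is Euler's function.

\begin{lemma}\label{lem:first}
Fix a function $0\le\omega(\xi)\ll\min(\xi^2,\xi^{-8})$ on $\R_{>0}$, and a continuous $g\ge0$ on $\R$ with $g(z),\widehat g(z)\ll(1+|z|)^{-2}$. For $Q\ge1$ and $0<\delta\le1$,
$$\int\sum_{p/q}\omega\Big(\frac qQ\Big)g\Big(\frac u\delta\Big)\d\nu(x)=\delta|\nu|\,\widehat g(0)\sum_q\omega\Big(\frac qQ\Big)\frac{c_q(0)}{q^2}+O\left([\nu]\delta^{1/2}Q^{-\beta}\right).$$
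The main term is $O(\delta|\nu|)$.
\end{lemma}

\begin{proof}
The sum over $p/q$ converges uniformly. Its $m$-th Fourier coefficient is
$$\delta\sum_q\omega(q/Q)\,c_q(m)\,q^{-2}\,\widehat g(\delta m/q^2).$$
The term $m=0$ gives the main term. For $m\ne0$ we use $|c_q(m)|\le(q,m)$ and $\sum_{q\le Z}(q,m)\le Z\tau(|m|)$. The coefficient is then
$$\ll\frac{\delta}{Q^2(1+\delta|m|/Q^2)^{2}}\sum_q\frac{(q,m)}{(1+q/Q)^6}\ll\frac{\delta\,\tau(|m|)}{Q(1+\delta|m|/Q^2)^{2}}.$$
Now apply \eqref{eq:l1} with $X=Q^2/\delta$.
\end{proof}

The choice $\omega=1_{[1,2)}$, $g(z)=(1+z^2)^{-1}$ shows that
\begin{equation}\label{eq:cusp}
\nu\{x\mid|u|\le2\delta\text{ for some }p/q\text{ with }Q\le q<2Q\}\ll\delta|\nu|+[\nu]\delta^{1/2}Q^{-\beta}.
\end{equation}

\begin{lemma}\label{lem:cuts}
Let $Q\ge1$ and $J\in\N$. For all $x$ outside a set of $\nu$-measure $O([\nu]2^{-J/2})$, there is an integer $0\le i\le J$ with $\F_x(2^iQ,1)\ne\varnothing$.
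\end{lemma}

\begin{proof}
Apply \eqref{eq:cusp} to the ranges $2^k\le q<2^{k+1}$ with $2^k\le Q$, taking $\delta=2^{k-J}/Q$. Outside a set of the stated measure we obtain $\|qx\|>2^{-J}/Q$ for all $q\le Q$.

For such an $x$, take consecutive continued fraction convergents with $q_{k-1}\le Q<q_k$. The errors $D_j:=q_jx-p_j$ alternate in sign, and
$$|D_k|<|D_{k-1}|,\qquad \frac1{2q_k}<|D_{k-1}|<\frac1{q_k}.$$
In particular $q_k<2^JQ$. The fraction $p/q:=(2p_k-p_{k-1})/(2q_k-q_{k-1})$ is reduced. It satisfies $q_k<q<2q_k$ and $|qx-p|=2|D_k|+|D_{k-1}|$. Hence $Q<q<2^{J+1}Q$ and $\frac12<|u|<6$.
\end{proof}

\section{Automorphic Preliminaries}

\subsection{Spectral decomposition}\label{sec:spectral}

Let $\pi$ be a cuspidal Hecke representation or a unitary Eisenstein series of level one, and let $\varphi\in\pi$ be a vector of pure weight. As in \cite[\S4.3]{DJ}, let $\mathcal D$ be the elliptic Laplacian and $S_{2,d}(\varphi):=\|\mathcal D^d\varphi\|_\pi$. Let $C_\pi$ be one plus the modulus of the Casimir eigenvalue. A fixed power of $C_\pi$ can be absorbed in $S_{2,d}(\varphi)$ by increasing $d$. We quote two facts.

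First, by \cite[\S\S4.4--4.5]{DJ},
\begin{equation}\label{eq:expansion}
\varphi(n(x)a(y))=\sum_{m\ne0}\frac{\lambda_\pi(|m|)}{\sqrt{|m|}}W_\varphi(my)e(mx)+O\left(y^{1/2}S_{2,d}(\varphi)\right).
\end{equation}
Here $W_\varphi(t)\ll_A|t|^{-A}S_{2,d}(\varphi)$ for each $A>-\frac12$, with $d=d(A)$. In the cuspidal case the $\lambda_\pi(m)$ are the normalized Hecke eigenvalues. For holomorphic forms and for Eisenstein series, $\lambda_\pi(m)\ll_\epsilon(mC_\pi)^\epsilon$.

Second, suppose that $\mu_y(\varphi)\ll y^\eta S_{2,d}(\varphi)$ for $0<y\le1$, uniformly in $\pi$ and $\varphi$. Then by \cite[Lemma 5.3]{DJ} there is an $\ell$ with
\begin{equation}\label{eq:reduction}
\mu_y(\phi)=m_\X(\phi)+O\left(y^\eta\|\mathcal D^\ell\phi\|_\infty\right),\qquad\phi\in C^{2\ell}_{\mathrm b}(\X).
\end{equation}

\subsection{Fourier coefficients}

The next bound is well known for a fixed $\pi$. We include a proof in order to track the dependence on $\pi$.

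\begin{lemma}\label{lem:eighth}
For $s>1$ we have $\sum_{m\ge1}|\lambda_\pi(m)|^8m^{-s}\ll_sC_\pi^{O(1)}$.
\end{lemma}

\begin{proof}
Only Maass cusp forms need an argument. Let $\alpha_p^{\pm1}$ be the Satake parameters, with $|\alpha_p|\ge1$. We have $|\lambda_\pi(p^k)|\le(k+1)|\alpha_p|^k$, and $|\alpha_p|^8\le p^{7/8}$ by Kim--Sarnak \cite[Appendix 2]{Kim}. So the Euler factor of our series at $p$ is $1+O(|\alpha_p|^8p^{-s})$, with an absolute constant. Since $\alpha_p$ is real or of modulus one, $|\alpha_p|^8\le1+\lambda_\pi(p^4)^2$.

The lift $\Pi:=\operatorname{Sym}^4\pi$ is automorphic on $\operatorname{GL}_5$ \cite{Kim}. It is cuspidal by the criterion of \cite{KS}, because non-trivial self-twists cannot occur in level one. The Dirichlet series $\log L(s,\Pi\times\widetilde\Pi)$ has non-negative coefficients, so it is at least $\sum_p\lambda_\pi(p^4)^2p^{-s}$. Our series is therefore at most $(\zeta(s)L(s,\Pi\times\widetilde\Pi))^{O(1)}$. Finally, $L(s,\Pi\times\widetilde\Pi)\ll_sC_\pi^{O(1)}$ by the functional equation and the Phragm\'en--Lindel\"of principle; see \cite{Li} for a much stronger bound.
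\end{proof}

\subsection{Sums of Kloosterman sums}

As usual, $S(m,n;q)$ denotes the Kloosterman sum.

\begin{lemma}\label{lem:kloos}
Let $f$ be an odd entire function of exponential type at most $1$ that decays rapidly on $\R$ and has $f'(0)=0$. For $m,n\in\N$,
$$\sum_{q\ge1}\frac{S(m,n;q)}qf\Big(\frac{4\pi\sqrt{mn}}q\Big)\ll\tau(m)\tau(n)\int_\R(1+z^2)|f(z)|\d z.$$
\end{lemma}

\begin{proof}
For odd $l\ge3$ the Petersson formula \cite[Chapter 14]{IK} reads
$$1_{m=n}+2\pi i^{-l-1}\sum_q\frac{S(m,n;q)}qJ_l\Big(\frac{4\pi\sqrt{mn}}q\Big)=\sum_G\omega_G\lambda_G(m)\lambda_G(n).$$
Here $G$ runs over the Hecke eigenbasis of the cusp forms of weight $l+1$, and $\omega_G>0$. Taking $m=n=1$ and using $|J_l(z)|\le|z/2|^l/l!$ for real $z$, we get $\sum_G\omega_G\ll1$ uniformly in $l$. By Deligne's bound $|\lambda_G(m)|\le\tau(m)$ \cite{Del}, the $q$-sum is $O(\tau(m)\tau(n))$ uniformly in $l$.

By the Paley--Wiener theorem, $f(z)=\int_{-1}^1g(\xi)\sin(z\xi)\d\xi$, where $g$ is smooth on $\R$, is supported in $[-1,1]$, and has $\|g\|_{C^2}\ll\int(1+z^2)|f(z)|\d z$. Substitute $\xi=\sin\theta$ and use $\sin(z\sin\theta)=2\sum_{l\ge1\text{ odd}}J_l(z)\sin l\theta$. This gives
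$$f=\sum_{l\ge1\text{ odd}}f_lJ_l,\qquad f_l=2\int_{-\pi/2}^{\pi/2}g(\sin\theta)\cos\theta\sin l\theta\d\theta\ll l^{-2}\|g\|_{C^2}.$$
Also $f_1=2f'(0)=0$. We conclude by summing over $l\ge3$. The bound on $J_l$ justifies interchanging the sums over $l$ and $q$.
\end{proof}

\subsection{Geodesic orbits}

For a function $\phi$ on $\X$ put $\phi_t(x):=\phi(n(x)a(e^{-t}))$, which is a function on $\T$. Let $k_0:=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\widetilde\phi:=\phi(\cdot\,k_0)$. The next lemma shows that $v$ encodes the future and $w$ the past.

\begin{lemma}\label{lem:coords}
Let $p/q\in\F_x(Q,1)$ and $t=2\log Q$. There are $\theta,\theta'\in[-4,4]$ such that, for all $s\ge0$,
$$\phi_{t+s}(x)=\phi_{s+\theta}(v)+O(e^{-s}\Sob_1(\phi)),\qquad\phi_{t-s}(x)=\widetilde\phi_{s+\theta'}(w)+O(e^{-s}\Sob_1(\phi)).$$
\end{lemma}

\begin{proof}
Let $\gamma=\left(\begin{smallmatrix}-\bar p&*\\q&-p\end{smallmatrix}\right)\in\SL_2(\Z)$ and $D=qx-p$. Reading \eqref{eq:uvw} in $\R$, we have
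\begin{equation}\label{eq:gamma}
\gamma n(x)=\begin{pmatrix}wq&vD\\q&D\end{pmatrix}.
\end{equation}
Put $y'=q^2y/u^2$ and $y''=1/(q^2y)$. Multiplying out, one finds
$$\gamma n(x)a(y)=\pm n(v)a(y')\begin{pmatrix}1&0\\uy'&1\end{pmatrix}=n(w)a(y'')k_0\,n(uy'').$$
Use the first expression with $y=e^{-t-s}$ and the second with $y=e^{-t+s}$. This proves the lemma with $\theta=2\log(|u|Q/q)$ and $\theta'=2\log(q/Q)$.
\end{proof}

We also need a deviation estimate for Lebesgue measure.

\begin{lemma}\label{lem:leb}
Let $\phi\in C^4_{\mathrm b}(\X)$ with $m_\X(\phi)=0$, let $b\in L^2([0,\infty))$ have compact support, and let $2\le r<\infty$. Then
$$\Big\|\int_0^\infty b(s)\phi_s\d s\Big\|_{L^r(\T)}\ll_r\|b\|_2\Sob_4(\phi).$$
\end{lemma}

\begin{proof}
Assume $\Sob_4(\phi)\le1$. A weak form of Str\"ombergsson's theorem \cite[Theorem 1]{Str} states that
$$\frac1L\int_0^L\phi(gn(z))\d z\ll\Big(\frac{\Ht(ga(L))}L\Big)^{1/3},\qquad g\in\X,\quad L\ge1.$$
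Let $E_k$ denote averaging over the dyadic intervals of length $2^{-k}$. For $2^k\le e^s$, the choice $L=e^s2^{-k}$ gives
$$E_k\phi_s(x)\ll L^{-1/3}\Ht(n(x)a(2^{-k}))^{1/3}.$$
If $y\le1\le H<\Ht(n(x)a(y))$, then $\|qx\|\le(y/H)^{1/2}$ for some $1\le q\le(Hy)^{-1/2}$. Such $x$ have Lebesgue measure at most $2/H$. Hence $\|E_k\phi_s\|_1\ll L^{-1/3}$, and so $\|E_k\phi_s\|_r\ll L^{-1/(3r)}$. For $2^k>e^s$ we use instead that $\phi_s$ has Lipschitz constant $O(e^s)$. With $E_{-1}:=0$, we obtain in all cases
$$\|(E_k-E_{k-1})\phi_s\|_r\ll e^{-|s-k\log2|/(3r)}.$$
Burkholder's square function inequality \cite{Bur} and Minkowski's inequality give $\|F\|_r^2\ll_r\sum_k\|(E_k-E_{k-1})F\|_r^2$. For $F=\int b(s)\phi_s\d s$ the right-hand side is
$$\ll\sum_{k\ge0}\Big(\int|b(s)|e^{-|s-k\log2|/(3r)}\d s\Big)^2\ll_r\|b\|_2^2,$$
by Cauchy--Schwarz.
\end{proof}

\section{Equidistribution above Dimension $4/7$}

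\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\frac47<s<\dim_{\ell^{8/7}}\mu$ and let $\varphi\in\pi$ be as in \S\ref{sec:spectral}. We have $W_\varphi(t)\ll|t|^{1/2-\epsilon}(1+|t|)^{-2}S_{2,d}(\varphi)$. Integrate \eqref{eq:expansion} against $\mu$. By H\"older's inequality, the sum over $m$ contributes
$$\ll y^{1/2-\epsilon}S_{2,d}(\varphi)\Big(\sum_{m\ne0}\frac{|\lambda_\pi(|m|)|^8}{(1+|m|y)^2}\Big)^{1/8}\Big(\sum_{m\ne0}\frac{|\widehat\mu(m)|^{8/7}}{(1+|m|y)^2}\Big)^{7/8}.$$
The first sum is $\ll y^{-1-\epsilon}C_\pi^{O(1)}$ by Lemma \ref{lem:eighth}, and the second is $\ll y^{s-1}$. After increasing $d$ we obtain
$$\mu_y(\varphi)\ll y^{\frac78(s-\frac47)-2\epsilon}S_{2,d}(\varphi).$$
The theorem follows from \eqref{eq:reduction}. Only $|\widehat\mu|$ has been used, so the bound is uniform over the translates of $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Comparison with the Fej\'er kernel gives
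$$\sum_{|m|\le X}|\widehat\mu_i(m)|^2\ll X\iint(1+X\|x-x'\|)^{-2}\d\mu_i(x)\d\mu_i(x')\ll X^{1-s_i}.$$
As in \cite{DJ}, Cauchy--Schwarz now yields $\dl(\mu_1\ast\mu_2)\ge\frac12(s_1+s_2)$. So the hypothesis of the relevant theorem holds.
\end{proof}

\section{Equidistribution above Dimension $1/2$}

\subsection{Test functions with small Fourier coefficients}

Let $K_0$ be the Fourier transform of a non-zero, even, non-negative smooth function supported in $[-\frac1{10},\frac1{10}]$, and put $K(z):=z^{10}K_0(z)^2$. Then $K$ is even and entire. On $\R$ it is a non-negative Schwartz function, it is positive for $0<|z|\le2$, and $\widehat K$ is supported in $[-1,1]$. For $Q\ge1$ and $0<\delta\le1$ we give the fraction $p/q$ the weight
$$\Omega:=K(Q/q)K(\delta/u)\ge0,$$
with $\Omega:=0$ if $u=0$. Note that $\Omega\gg1$ on $\F_x(Q,\delta)$.

\begin{lemma}\label{lem:flat}
Let $j,k\ge R\ge2$ be integers, and put
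$$F_{j,k}(x):=\sum_{p/q}\Omega\;e(jv+kw)\,e\Big(\frac{Q^2u}{Rq^2}\Big).$$
Then $\nu(F_{j,k})\ll[\nu]\,(j+k)^7\delta^{-7}Q^{-\beta}$.
\end{lemma}

\begin{proof}
Put $n=j+k$, $m_0=Q^2/R$ and $\Psi(u):=K(\delta/u)e(-j/u)$. With $\Psi(0):=0$, the function $\Psi$ is smooth on $\R$. The series for $F_{j,k}$ converges uniformly. Since $jv+kw=nw-j/u$, unfolding the sum over $p$ gives
\begin{equation}\label{eq:unfold}
\widehat F_{j,k}(m)=\sum_{q\ge1}\frac{S(m,n;q)}{q^2}K\Big(\frac Qq\Big)\widehat\Psi\Big(\frac{m-m_0}{q^2}\Big).
\end{equation}
The function $z\mapsto\Psi(\delta z)$ has $L^1$-norm $O(1)$, and its fourth derivative has $L^1$-norm $O((j/\delta)^4)$. Hence
\begin{equation}\label{eq:psidecay}
\widehat\Psi(s)\ll j^4\delta^{-7}(1+|s|)^{-4},\qquad s\in\R.
\end{equation}

We next examine $\Psi$ in the complex plane. It is holomorphic on $\C\setminus\{0\}$ and is $O(|u|^{-10})$ at infinity. Moreover,
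$$\Psi(u)=\int_{-1}^1\widehat K(\xi)\,e\Big(-\frac{j+\delta\xi}u\Big)\d\xi,\qquad\text{where } 0\le j+\delta\xi\le j+1.$$
So $\Psi$ is bounded in the closed upper half-plane, and $\Psi(u)\ll e^{2\pi(j+1)/|u|}$ everywhere. In the integral defining $\widehat\Psi(s)$ we may therefore indent the contour above $0$. Closing it upwards gives $\widehat\Psi(s)=0$ for $s\le0$. Closing it downwards gives
$$\widehat\Psi(s)=G(s):=-\oint_{|u|=r}\Psi(u)e(-su)\d u,\qquad s\ge0,$$
for any $r>0$. The function $G$ is entire. The choice $r=\sqrt{(j+1)/|s|}$ shows that $G(s)\ll_j\exp(4\pi\sqrt{(j+1)|s|})$ for complex $s$ with $|s|\ge1$.

It follows that \eqref{eq:unfold} vanishes for $m\le m_0$. Let $m>m_0$ and $\Lambda=4\pi\sqrt{mn}$. Then \eqref{eq:unfold} is the sum in Lemma \ref{lem:kloos} for
$$f(z):=\frac z\Lambda K\Big(\frac{Qz}\Lambda\Big)G\Big(\frac{(m-m_0)z^2}{\Lambda^2}\Big).$$
This function is odd and entire, decays rapidly on $\R$, and has $f'(0)=0$. Since $(k-1)m_0\ge Q^2/2$, its type is at most
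$$\frac{2\pi Q+4\pi\sqrt{(j+1)(m-m_0)}}\Lambda\le\frac{\sqrt{(k-1)m_0}+\sqrt{(j+1)(m-m_0)}}{\sqrt{(j+k)m}}\le1,$$
by Cauchy--Schwarz. Thus Lemma \ref{lem:kloos} applies.

Substitute $z=\Lambda\xi/Q$, and note that $\Lambda\ge Q$ and $m_0\le Q^2/2$. By \eqref{eq:psidecay} and the vanishing of $K$ at $0$,
\begin{align*}
\int_\R(1+z^2)|f(z)|\d z&\le\frac{\Lambda^3}{Q^4}\int_\R(1+\xi^2)|\xi|K(\xi)\Big|\widehat\Psi\Big(\frac{m-m_0}{Q^2}\xi^2\Big)\Big|\d\xi\\
&\ll\frac{\Lambda^3}{Q^4}\cdot\frac{j^4\delta^{-7}}{(1+m/Q^2)^{4}}.
\end{align*}
Therefore $\widehat F_{j,k}(m)\ll n^7\delta^{-7}\tau(m)Q^{-1}(1+m/Q^2)^{-2}$. We conclude by \eqref{eq:l1} with $X=Q^2$.
\end{proof}

\subsection{Past and future}

The following proposition is the common source of Theorems \ref{thm2} and \ref{thm3}.

\begin{prop}\label{prop:key}
There is a $\kappa=\kappa(\beta)\in(0,1)$ with the following property. Let $Q\ge1$ and $\delta,\rho\in[Q^{-\kappa},1]$. Let $E\subset\T$ be a closed set whose $Q^{-\kappa}$-neighbourhood has Lebesgue measure at most $\rho$. Then
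$$\int\#\{p/q\in\F_x(Q,\delta)\mid v\in E\text{ and }w\in E\}\d\nu(x)\ll\rho^{1/4}\delta|\nu|+[\nu]Q^{-\beta/2}.$$
The implied constant depends only on $\beta$.
\end{prop}

\begin{proof}
Put $L=Q^\kappa$ and $R=\lceil2\rho^{-1/4}\rceil$. The $L^{-1}$-neighbourhood of the dilate $RE\subset\T$ has measure at most $R\rho$. So there is a smooth $f:\T\to[0,1]$ with $f=1$ on $RE$, with $\widehat f(0)\le R\rho$, and with $f^{(l)}\ll_lL^l$. For $\Im z\ge0$ define
$$H(z):=\rho+\widehat f(0)+2\sum_{j\ge1}\widehat f(j)e(jz),\qquad h(z):=\Big(1+\frac1{H(z)}\Big)^{-1/3}=\sum_{j\ge0}h_je(jz).$$
We have $\Re H=\rho+f$ on $\R$, and hence $\Re H\ge\rho$ throughout. Thus $h$, defined by the principal branch, is holomorphic in $e(z)$. It satisfies
$$|h|\le1,\qquad|\arg h|\le\frac\pi6,\qquad|h|\ge2^{-1/3}\text{ on }RE,\qquad0<h_0\le(\rho+R\rho)^{1/3}\ll\rho^{1/4}.$$
On $\R$ we have $|H|\ge L^{-1}$ and $H^{(l)}\ll_lL^{l+2}$. Bounding the ninth derivative of $h$ therefore gives $\sum_jj^7|h_j|\ll L^{C}$ for an absolute constant $C$.

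The real part of $h(Rv)h(Rw)$ is always non-negative, and it is at least $\frac14$ when $v,w\in E$. Since $\nu$ and $\Omega$ are non-negative, the integral in the proposition is
\begin{equation}\label{eq:positive}
\ll\Re\int\sum_{p/q}\Omega\,h(Rv)h(Rw)\d\nu(x).
\end{equation}
Both $h_0$ and $1/R$ are $O(\rho^{1/4})$, so
$$h(Rv)h(Rw)=(h(Rv)-h_0)(h(Rw)-h_0)\,e\Big(\frac{Q^2u}{Rq^2}\Big)+O\Big(\rho^{1/4}\Big(1+\frac{Q^2|u|}{q^2}\Big)\Big).$$
We have $\Omega\cdot(1+Q^2|u|/q^2)\ll\omega(q/Q)g(u/\delta)$, where $\omega(\xi)=\min(\xi^2,\xi^{-8})$ and $g(z)=(1+z^2)^{-1}$. By Lemma \ref{lem:first}, the error term contributes $O(\rho^{1/4}\delta|\nu|+[\nu]Q^{-\beta})$ to \eqref{eq:positive}. By Lemma \ref{lem:flat}, the first term contributes
$$\Re\sum_{j,k\ge1}h_jh_k\,\nu(F_{Rj,Rk})\ll[\nu](R/\delta)^7L^{2C}Q^{-\beta}\ll[\nu]L^{2C+14}Q^{-\beta}.$$
It remains to take $\kappa=\beta/(4C+28)$.
\end{proof}

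\subsection{Ergodic integrals}

In this subsection $\mu$ is a probability measure with $[\mu]<\infty$, and constants may depend on $[\mu]$. We take $\phi$ real, with $m_\X(\phi)=0$ and $\Sob_5(\phi)\le1$. For $T>0$ put $I_T:=[T,(1+\kappa/4)T]$.

\begin{lemma}\label{lem:onecut}
Let $b\in L^2(\R)$ be supported in $I_T$, let $t_0\in I_T$, and put
$$Z(x):=\min\Big(\Big|\int_{t<t_0}b(t)\phi_t(x)\d t\Big|,\ \Big|\int_{t>t_0}b(t)\phi_t(x)\d t\Big|\Big).$$
Then $\|Z\|_{L^r(\mu)}\ll_r\|b\|_2$ for every $1\le r<\infty$.
\end{lemma}

\begin{proof}
Assume $\|b\|_2=1$ and fix $A\ge1$. It suffices to show that $\mu\{Z>V\}\ll_AV^{-A}\log V$ when $V$ is large in terms of $A$ and $\beta$. Since $Z\le\sqrt T$, we may assume $T\ge V^2$.

Let $J=\lceil2A\log_2V\rceil$. For $0\le i\le J$ put $Q_i=2^ie^{t_0/2}$ and $t_i=2\log Q_i$. For $z\in\T$ define
$$M_i(z):=\sup_{|\theta|\le4}\Big|\int_0^\infty b(t_i+s)\phi_{s+\theta}(z)\d s\Big|+\sup_{|\theta|\le4}\Big|\int_0^\infty b(t_i-s)\widetilde\phi_{s+\theta}(z)\d s\Big|.$$
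The supremum of a function of $\theta$ is controlled by the $L^1[-4,4]$-norms of the function and of its derivative. The derivatives of $\phi$ and $\widetilde\phi$ along the geodesic flow again have mean zero. Hence Lemma \ref{lem:leb} gives $\|M_i\|_{L^r(\T)}\ll_r1$ for all $r$.

Only $s\le\kappa T/4+2J\le\kappa T/2$ contributes to $M_i$. So $M_i$ has Lipschitz constant $O(e^{\kappa T/2})=O(Q_i^\kappa)$. The $Q_i^{-\kappa}$-neighbourhood of $E_i:=\{M_i\ge V/2\}$ is therefore contained in $\{M_i\ge V/4\}$. By Markov's inequality it has Lebesgue measure at most $\rho:=V^{-4A}$. Note that $\rho\ge T^{-2A}\ge Q_i^{-\kappa}$.

By Lemma \ref{lem:cuts}, outside a set of $\mu$-measure $O(V^{-A})$ there are $i\le J$ and $p/q\in\F_x(Q_i,1)$. Suppose also that $Z(x)>V$. Moving the cut from $t_0$ to $t_i$ changes each of the two integrals by at most $\sqrt{2J}$. Lemma \ref{lem:coords} then shows that $M_i(v)$ and $M_i(w)$ both exceed $V-\sqrt{2J}-O(1)\ge V/2$. That is, $v,w\in E_i$. By Proposition \ref{prop:key}, for each $i$ the set of such $x$ has measure $\ll V^{-A}+Q_i^{-\beta/2}\ll V^{-A}$. Summing over $i$ finishes the proof.
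\end{proof}

\begin{prop}\label{prop:moments}
Let $T>0$ and $2<r<\infty$, and let $b\in L^2(\R)$ be supported in $[T,2T]$. Then
$$\Big\|\int b(t)\phi_t\d t\Big\|_{L^r(\mu)}\ll_r\|b\|_2.$$
\end{prop}

\begin{proof}
The interval $[T,2T]$ is covered by $O(1)$ intervals $I_{T'}$. So we may assume that $b$ is supported in $I_T$ and that $\|b\|_2=1$. Bisect $I_T$ repeatedly, in such a way that each of the $2^k$ intervals $I$ of generation $k$ has $\int_I|b|^2=2^{-k}$.

Write $\Sigma_I:=\int_Ib(t)\phi_t\d t$. If $I',I''$ are the children of $I$, put $Z_I:=\min(|\Sigma_{I'}|,|\Sigma_{I''}|)$, so that
$$|\Sigma_I|\le Z_I+\max(|\Sigma_{I'}|,|\Sigma_{I''}|).$$
In generation $k$ we have $|\Sigma_I|\le\sqrt T\,2^{-k/2}$, which tends to zero. Iteration therefore gives
$$|\Sigma_{I_T}|\le\sum_{k\ge0}\ \max_{I\text{ of generation }k}Z_I.$$
By Lemma \ref{lem:onecut} applied to $b1_I$, we have $\|Z_I\|_{L^r(\mu)}\ll2^{-k/2}$. The $k$-th term thus has $L^r(\mu)$-norm $O(2^{k/r-k/2})$, and these norms are summable.
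\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may normalize $\phi$ as above. Take $T=\log(1/Y)$ and $b(t)=\mu(\phi_t)1_{[T,2T]}(t)$. Proposition \ref{prop:moments} gives
$$\|b\|_2^2=\mu\Big(\int b(t)\phi_t\d t\Big)\ll\|b\|_2,$$
which is \eqref{eq:meansquare}.

Next, decompose $[0,T]$ dyadically. The same proposition gives $\|\int_0^T\phi_t\d t\|_{L^r(\mu)}\ll_rT^{1/2}$. Hence $|\int_0^T\phi_t(x)\d t|>T^{1/2+\epsilon}$ holds on a set of measure $O(T^{-r\epsilon})$. Take $r>\max(2,1/\epsilon)$ and apply the Borel--Cantelli lemma along $T\in\N$. Since $\phi$ is bounded, \eqref{eq:generic} follows.
\end{proof}

\subsection{Khintchine's theorem}

We first show that good approximations do not cluster.

\begin{lemma}\label{lem:block}
There are $\sigma,c\in(0,1)$, depending only on $\beta$, such that the following holds for all $T$ large in terms of $\beta$. Let $\I\subset\N\cap[T,(1+\kappa/3)T]$. For $i\in\I$ let $\delta_i\ge i^{-2}$, and assume $S:=\sum_{i\in\I}\delta_i\le\sigma$. Let $U$ be the set of $x$ with $\F_x(2^i,\delta_i)\ne\varnothing$ for some $i\in\I$. Then
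$$\nu(U)\ge cS|\nu|-O\left([\nu]2^{-\beta T/2}\right).$$
\end{lemma}

\begin{proof}
Call the elements of $\bigcup_{i\in\I}\F_x(2^i,\delta_i)$ \emph{hits}, and let $N(x)$ be their number. Apply Lemma \ref{lem:first} with $\omega=1_{[1,2)}$ and a bump function $g\le1_{[1/2,6]}$. Since $\sum_{Q\le q<2Q}c_q(0)q^{-2}\gg1$, there is an absolute $c_0>0$ with
\begin{equation}\label{eq:hits}
\nu(N)\ge c_0S|\nu|-O([\nu]2^{-\beta T}).
\end{equation}

Let $p/q\in\F_x(2^i,\delta_i)$ and $p'/q'\in\F_x(2^{j},\delta_{j})$ be distinct hits. Put $D=qx-p$ and $D'=q'x-p'$. Then $\Delta:=|q'D-qD'|=|qp'-pq'|$ is a positive integer. We take $\sigma<\frac1{12}$, so that $|qD|,|q'D'|<\frac12$. If $q\le q'$ then $|D'|<|D|$, for otherwise $\Delta<1$. In particular, distinct hits have distinct denominators.

Let $v,w$ and $\gamma$ be attached to $p/q$. The integer vector $\gamma(p',q')^{\mathsf T}$ has second entry $\pm\Delta$. Taking its determinant with each column of \eqref{eq:gamma} gives
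$$\|\Delta v\|\le|D'/D|,\qquad\|\Delta w\|\le q'/q.$$
If $q'>q$, put $B=2^{j-i}\delta_i$. Then $\Delta\le2q'|D|\le24B$ and $\|\Delta v\|\le24\delta_j/B$. If $q'<q$, put $B=2^{i-j}\delta_j$. Then $\Delta\le2q|D'|\le24B$ and $\|\Delta w\|\le2\delta_j/B$. Thus, if $p/q$ is neither the first nor the last hit in order of denominators, both $v$ and $w$ lie in
$$E_i:=\bigcup_{j\in\I}\ \bigcup_{B\in\{2^{j-i}\delta_i,\,2^{i-j}\delta_j\}}\ \bigcup_{1\le\Delta\le24B}\{z\in\T\mid\|\Delta z\|\le24\delta_j/B\}.$$
Here $B\le2^{\kappa T/3}$. So the $2^{-\kappa i}$-neighbourhood of $E_i$ has measure
$$\ll\sum_{j\in\I}\left(\delta_j+2^{2\kappa T/3-\kappa i}\right)\ll\sigma+T2^{-\kappa T/3}\ll\sigma.$$

Let $N^*(x)$ count the hits that are neither first nor last. Apply Proposition \ref{prop:key} with $Q=2^i$, $\delta=\delta_i$ and $\rho\asymp\sigma$, which is allowed for large $T$. Summing over $i$ gives
$$\nu(N^*)\ll\sigma^{1/4}S|\nu|+[\nu]2^{-\beta T/2}.$$
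Since $N\le2\cdot1_U+N^*$, the lemma follows from \eqref{eq:hits} once $\sigma$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The convergence half is Yu's theorem. It also follows from \eqref{eq:cusp} with $Q=2^i$ and $\delta=2^i\psi(2^i)$, by the Borel--Cantelli lemma.

Suppose that $\sum\psi(q)=\infty$, and start from $\delta_i=\frac172^i\psi(2^{i+1})$. Then $\sum\delta_i=\infty$. Divide the indices into the blocks $[(1+\kappa/3)^l,(1+\kappa/3)^{l+1})$. We make three reductions, each of which preserves divergence. First, keep only the blocks with $l$ in a suitable residue class to a large fixed modulus. Second, scale the $\delta_i$ down so that every block has sum at most $\sigma$. Third, discard the indices with $\delta_i<i^{-2}$, together with any finite number of blocks.

We are left with sets $\I_1,\I_2,\dots$ as in Lemma \ref{lem:block}. Their least elements $T_k$ and their sums $S_k$ satisfy
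$$T_{k+1}\ge48T_k/\beta,\qquad\sum_kS_k=\infty,$$
and $T_1$ is as large as we please. Let $U_k$ be the corresponding sets of $x$; these are $\Z$-periodic.

Choose smooth functions $\chi_k:\T\to[0,1]$ with $\|\chi_k\|_{C^l}\ll2^{6lT_k}$ for $l\le2$, such that $\chi_k=0$ on $U_k$ and $\chi_k=1$ outside the $2^{-6T_k}$-neighbourhood of $U_k$. If $\chi_k(x)\ne1$, there are $i\in\I_k$ and $p/q$ with $2^i\le q<2^{i+1}$ and $|u|\le6\delta_i+q^22^{-6T_k}<7\delta_i$. Then $\|qx\|<\psi(q)$.

Put $\nu_0=\mu$ and $\nu_k=\chi_1\cdots\chi_k\mu$. By \eqref{eq:mult} we have $[\nu_{k-1}]\ll_\mu2^{12T_{k-1}}\le2^{\beta T_k/4}$, where $T_0:=0$. Lemma \ref{lem:block} gives
$$|\nu_{k-1}|-|\nu_k|\ge\nu_{k-1}(U_k)\ge cS_k|\nu_{k-1}|-O_\mu(2^{-\beta T_k/4}).$$
Summing over $k$ shows that $\sum S_k|\nu_{k-1}|<\infty$. Since $|\nu_k|$ is non-increasing and $\sum S_k=\infty$, we get $|\nu_k|\to0$. So for $\mu$-almost every $x$ some $\chi_k(x)$ differs from $1$, and $\|qx\|<\psi(q)$ has a solution with $q\ge2^{T_1}$. Letting $T_1\to\infty$ completes the proof.
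\end{proof}

\end{document}
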